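\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{Remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Ub}{\overline U}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
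\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hess}{Hess}

\title{Dimension-free bounds for torsion and monodromy\\ in terms of canonical volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A\to Z$ be a family of complex abelian varieties with real multiplication by a field $E$, whose moduli map is generically finite. We prove that if $\dim Z\ge 7$, then the exponent of the torsion in the Mordell--Weil group is bounded in terms of the canonical volume of $Z$ alone. The bound does not involve the dimension of the fibers or the locus of bad reduction. No such bound exists over curves.

In fact, the canonical volume determines the projective monodromy group and its trace field up to finitely many possibilities. Hence, among the Hilbert modular varieties of all dimensions, only those of finitely many fields contain a generic subvariety of dimension at least $7$ and bounded volume. We prove a similar finiteness theorem for integral variations of Hodge structure with simple monodromy and of given rank over an arbitrary number field.
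\end{abstract}

\maketitle

\section*{Introduction}

Merel \cite{Mer} bounded the torsion of an elliptic curve over a number field in terms of the degree of the field. Over complex function fields, the corresponding statement is now known for abelian varieties. Bakker and Tsimerman \cite{BT} treated real multiplication, and Looper and Yap the general case:

\begin{theorem*}(\cite{LY}; see also \cite{GG})
The torsion of a traceless abelian variety of dimension $g$ over the function field of a complex curve is bounded in terms of $g$ and the genus of the curve.
\end{theorem*}

For a base $Z$ of higher dimension, the genus is replaced by the \emph{canonical volume} $\widetilde{\vol}_Z$, the volume of the canonical bundle of a smooth projective model. Let $E$ be a totally real field of degree $g$. An abelian scheme $A\to Z$ of relative dimension $g$ has \emph{real multiplication} if $E$ embeds in $\End(A)\otimes\Q$. It has \emph{no isotrivial directions} if its moduli map is generically finite. Memariansorkhabi \cite{Mem} bounded the torsion of the group $A(Z)$ of rational sections of such a family, with multiplication by $\mathcal O_E$, in terms of $g$ and $\widetilde{\vol}_Z$.

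These bounds all depend on $g$; the one in \cite{Mem} allows points of order exponential in $g$. Our first result removes this dependence when the base has large enough dimension.

\begin{introthm}\label{A}(Theorems \ref{finite} and \ref{torsion})
For every $v\ge0$ there is an integer $M=M(v)\geq 1$ with the following property. Let $Z$ be a complex integral quasi-projective variety with $\dim Z\ge7$ and $\widetilde{\vol}_Z\le v$. Let $A\to Z$ be an abelian scheme of any relative dimension, with real multiplication and without isotrivial directions. Then
\[
A(Z)_{\mathrm{tor}}\subseteq A(Z)[M].
\]
Moreover, the projective monodromy groups of all these families form finitely many conjugacy classes of subgroups of $\mathrm{PGL}_2(\C)$.
\end{introthm}

\begin{Remark*}[\textbf{Failure over curves}]
Let $p$ be an odd prime and $\varpi=\zeta_p+\zeta_p^{-1}-2$. There is a hypergeometric abelian scheme over $\mathbb P^1\setminus\{0,1,\infty\}$ with real multiplication by $\Z[\varpi]$ and monodromy generated by
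$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\ \varpi&1\end{smallmatrix}\right)$; see \cite[\S1]{Dar}. Both matrices fix the first basis vector modulo $\varpi$. So there is a section of order $p$ over a base of volume zero, for every $p$.
\end{Remark*}

Call a subvariety of a Hilbert modular variety for $E$ \emph{generic} if the abelian variety at a very general point has endomorphism algebra exactly $E$. The volume also bounds the field.

\begin{introcor}\label{B}(Theorem \ref{finite} and Lemma \ref{RM})
Fix $v\geq 0$. Among the totally real fields of all degrees, only finitely many have a Hilbert modular variety, of any level, that contains a generic subvariety of dimension at least $7$ and canonical volume at most $v$.
\end{introcor}

The phenomenon is not special to real multiplication. Let $\V$ be a polarizable integral variation of Hodge structure on a smooth variety $U$. Suppose that a number field $E$ acts on $\V_\Q$ by flat endomorphisms. By the \emph{rank} of $\V$ we mean $r=\dim_E\V_\Q$. An embedding $\tau\colon E\to\C$ gives an $r$-dimensional representation $V_\tau$ of $\pi_1(U)$. We call $\V$ \emph{simple} if $V_\tau$ is irreducible and the Zariski closure of the monodromy in $\mathrm{PGL}(V_\tau)$ is a connected simple group. This does not depend on $\tau$. The \emph{trace field} is generated by the traces of the monodromy in the adjoint representation of that group. We say that $\V$ has no isotrivial directions if its period map is generically immersive.

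\begin{introthm}\label{C}(Theorems \ref{finite} and \ref{torsion})
For every $r$ there is an integer $m_0(r)$ with the following property. Fix $m\ge m_0(r)$ and $v\geq 0$. Consider the simple variations $\V$ of rank $r$ without isotrivial directions, over all number fields $E$ and on all smooth quasi-projective varieties $U$ with $\dim U=m$ and $\widetilde{\vol}_U\le v$.
\begin{enumerate}[label=(\roman*)]
\item Their projective monodromy groups form finitely many conjugacy classes in $\mathrm{PGL}_r(\C)$. In particular, only finitely many trace fields occur.
\item One integer $M(r,m,v)\geq 1$ annihilates all the groups $H^0(U,\V\otimes\Q/\Z)$.
\end{enumerate}
\end{introthm}

\begin{Remark*}[\textbf{What is not proved}]
Our bounds are not explicit. We do not know whether the torsion bound of Theorem \ref{A} holds for $2\le\dim Z\le6$. We also prove nothing new about rational points over number fields.
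\end{Remark*}

\subsection*{Previous results and comparison}
\begin{enumerate}[leftmargin=*]
\item \textbf{Geometric torsion.} The closest results are \cite{BT,Mem}. They show that a level $\eta$ forces positivity once $|\mathrm{Nm}(\eta)|^{1/g}$ is large. A given prime of residue degree one has no effect on this quantity as $g\to\infty$. The results of \cite{LY,GG} apply to all traceless abelian varieties, but they too fix $g$. Our positivity estimate does not use the torsion point at all.

\item \textbf{Finiteness of monodromy.} The theorems of Faltings \cite{Fal} and Deligne \cite{Del} fix the open variety $U$ and the rank over $\Q$. Theorem \ref{C} fixes neither. The divisor of degeneration and the degree of $E$ are both arbitrary.

\item \textbf{Positivity of subvarieties.} Brunebarbe \cite{Bru} and Cadorel \cite{Cad} obtain positivity from level structures and curvature. The Arakelov inequality of \cite{Bru}, as used in \cite{Mem}, has the coefficient $1/g$ in every dimension. For a generic $m$-fold our coefficient is $m/g$. The number $7$ is the first integer above the constant $2\pi$ in the cusp estimate of \cite{BT}. It is also Tsuyumine's threshold \cite{Tsuy} for the Hilbert modular varieties themselves to be of general type.

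\item \textbf{Rigidity.} Nonrigid representations tend to factor through varieties of small dimension; see \cite{Kat}, and \cite{CS} in rank two. Proposition \ref{rigid} is a cohomological form of this principle. Playing functional transcendence against Griffiths transversality, as we do in \S\ref{trans}, is an idea taken from \cite{BKU}.
\end{enumerate}

\subsection*{Strategy of proofs}
We show that the volume controls the degree of the divisor $D$ along which the monodromy is nontrivial. The period domain is a product over the real places of the trace field. By the Ax--Schanuel theorem, the base dominates every partial product whose dimension is at most its own. Averaging the resulting Jacobians gives a metric on the canonical bundle whose curvature grows with $\dim U$, but which has a pole along $D$. We remove this pole at a cost in curvature that is independent of the field. For infinite local monodromy we use Kiselman's minimum principle. For finite local monodromy we use ages, as in \cite{Tai}, and Breuillard's height gap, as in the arithmetic Margulis lemma of \cite{FHR}.

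The outcome is that $K-\frac1{10}D$ is big. A bound on the volume then leaves finitely many topological types for an open set carrying the monodromy. A second use of Ax--Schanuel shows that the monodromy is rigid, and finiteness follows.

\section{Hodge-theoretic preliminaries}

Throughout, $\V$ is a simple variation of rank $r$ without isotrivial directions, on a smooth connected quasi-projective variety $U$ of dimension $m$. The letter $C$ denotes positive constants that depend only on $r$. Constants in $O(\cdot)$ may depend on $\V$.

\subsection{The adjoint variation}
Let $\fg\subset\End(V_\Q)$ be the Lie algebra of the Zariski closure of the monodromy group. It is semisimple, it is a subvariation of weight zero of $\End(\V_\Q)$, and the Higgs field of $\V$ takes values in it \cite{And}. Exactly one simple ideal of $\fg_\C$ acts nontrivially on each $V_\tau$, and the Galois group permutes the $\tau$ transitively. Hence $\fg$ is absolutely simple over a number field $F$. The Weil operator is an inner Cartan involution, so $F$ is totally real.

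Let $G$ be the adjoint $F$-group with Lie algebra $\fg$, and put $q=\dim G<r^2$. Since $\V$ is simple, the monodromy acts on $\fg$ through a homomorphism
\[
\rho\colon\pi_1(U)\longrightarrow G(F).
\]
Its image $\Gamma$ preserves a lattice in $\fg$. It is Zariski dense in $\prod_\sigma G_\sigma(\C)$, where $\sigma$ runs over the real places of $F$. By density, no two places agree on all the traces $\tr\Ad\gamma$. So $F$ is the trace field.

Each $\fg_\sigma=\fg\otimes_{F,\sigma}\R$ is a real variation. Its period map $\Phi_\sigma$ sends the universal cover $\widetilde U$ to a connected open orbit $\cD_\sigma$ in a flag variety of $G_\sigma(\C)$. Let $\Sigma$ be the set of places where $G_\sigma(\R)$ is noncompact; at the other places $\cD_\sigma$ is a point. Put
\[
n=|\Sigma|,\qquad \av f_\sigma=\frac1n\sum_{\sigma\in\Sigma}f_\sigma,\qquad
\cD_S=\prod_{\sigma\in S}\cD_\sigma,\qquad \Phi_S=(\Phi_\sigma)_{\sigma\in S}
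\]
for $S\subset\Sigma$. We drop the subscript when $S=\Sigma$. The map $\Phi$ is generically immersive, and $\Gamma$ acts properly discontinuously on $\cD$.

We call $\V$ \emph{split} if $\fg_\sigma\simeq\mathfrak{sl}_2(\R)$ at every real place. In that case $n=[F:\Q]$ and $\cD=\mathbb H^n$.

\begin{Lemma}\label{RM}
Let $\V$ be the first homology of a non-isotrivial abelian scheme with real multiplication by $E$. Alternatively, let $\V$ be the variation with fiber $\mathfrak{sl}_2(E)$ on a smooth open part, avoiding the elliptic points, of a positive-dimensional subvariety of a Hilbert modular variety. Then $\V$ is simple and split, and $F\subset E$. If the very general abelian variety of the family has endomorphism algebra $E$, then $F=E$.
\end{Lemma}

\begin{proof}
At each embedding of $E$, the monodromy Lie algebra is a nonzero semisimple subalgebra of $\mathfrak{sl}_2(\R)$, so it is all of $\mathfrak{sl}_2(\R)$. This gives the first assertion.

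For the second, pass to a finite cover carrying the abelian scheme, and let $V_\tau$ be the rank two summands of its homology. If $\tau\neq\tau'$ agree on $F$, then $V_\tau\simeq V_{\tau'}$ on a further finite cover. So there are flat endomorphisms outside $E$. Each $V_\tau$ is irreducible and has the same two Hodge types. By the theorem of the fixed part, all flat endomorphisms therefore have type $(0,0)$, and they come from endomorphisms of the abelian scheme.
\end{proof}

\subsection{Transcendence and rigidity}\label{trans}
A complex algebraic group is \emph{sparse} if no proper connected Lie subgroup is Zariski dense. A connected group with perfect Lie algebra is sparse, because a Lie subalgebra and its algebraic hull have the same derived algebra. We use the following form of the Ax--Schanuel theorem.

\begin{theorem}(\cite[Theorem A]{BCFN})\label{AS}
Let $P\to U$ be an algebraic principal bundle with a flat algebraic connection. Suppose that its structure group $G'$ is sparse and that the monodromy is Zariski dense in $G'$. Let $W\subset P$ be an irreducible subvariety, and let $\mathcal W$ be an irreducible analytic subset of the intersection of $W$ with a horizontal leaf. If $\dim W<\dim\mathcal W+\dim G'$, then $\mathcal W$ projects into a subvariety of $U$ on whose smooth locus the monodromy is not Zariski dense.
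\end{theorem}

\begin{Lemma}\label{develop}
Let $G'$ be either $\prod_{\sigma\in S}G_\sigma(\C)$ or $G_\sigma(\C)\ltimes\fg_{\sigma,\C}$. Let $P$ be as in Theorem \ref{AS}, with monodromy inducing $\rho$ on each simple factor. Let $P_Q\subset P$ be an algebraic reduction to a connected subgroup $Q$ with $\dim G'/Q\le m$. Then the developing map $\widetilde U\to G'/Q$ of $P_Q$ is generically submersive.
\end{Lemma}

\begin{proof}
Suppose not. Then every fiber of the developing map has dimension greater than $m-\dim G'/Q\ge0$ at each of its points. Locally, these fibers are the intersections of $P_Q$ with leaves, and $\dim P_Q=m+\dim Q$. By Theorem \ref{AS}, $U$ is covered by positive-dimensional subvarieties with non-dense monodromy.

The smooth loci of subvarieties of $U$ occur in countably many algebraic families. After stratifying, each family is a topological fiber bundle over a smooth connected base. So one family with non-dense monodromy dominates $U$. The fundamental group of its total space has image of finite index in $\pi_1(U)$, and it normalizes the image of the fundamental group of a fiber. Hence the Zariski closure of the monodromy of a fiber is a proper normal subgroup of $G'$.

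Such a subgroup has trivial image in some $G_\sigma(\C)$. Thus $\rho$ is trivial on the fibers, and $\Phi$ is constant on them by the theorem of the fixed part. This is impossible, since $\Phi$ is generically immersive.
\end{proof}

\begin{Proposition}\label{submersion}
If $\dim\cD_S\le m$, then $\Phi_S$ is generically submersive. If $m\ge q$, then $\cD_\sigma$ is an irreducible bounded symmetric domain for every $\sigma\in\Sigma$.
\end{Proposition}

\begin{proof}
The Hodge filtrations are algebraic \cite{Sch}. They give a reduction to a parabolic subgroup with developing map $\Phi_S$, so Lemma \ref{develop} applies. If $m\ge q$, we may take $S=\{\sigma\}$. Then every tangent vector of $\cD_\sigma$ is horizontal, so $\fg_\sigma$ has only the types $(-1,1)$, $(0,0)$ and $(1,-1)$.
\end{proof}

\begin{Proposition}\label{rigid}
If $m\ge q$, then $H^1(U,\fg)=0$.
\end{Proposition}

\begin{proof}
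Restriction to a dense Zariski open set is injective on $H^1$, so we may assume that $U$ is affine. Suppose that the $F$-vector space $H^1(U,\fg)$ is nonzero, and fix $\sigma\in\Sigma$. The space $H^1(U,\fg_\sigma)$ carries a real mixed Hodge structure of weights at least $1$, whose Hodge filtration comes from the filtered logarithmic de Rham complex \cite{Sai}. By Hodge symmetry, $\Fil^1H^1\ne0$. So some nonzero class is represented by a closed algebraic form
\[
\eta\in H^0\bigl(U,\Omega^1_U\otimes\Fil^0(\fg_\sigma\otimes\mathcal O_U)\bigr).
\]

The form $\eta$ defines a flat affine bundle with group $G'=G_\sigma(\C)\ltimes\fg_{\sigma,\C}$. Its monodromy is Zariski dense. Indeed, $\fg_{\sigma,\C}$ is irreducible, so otherwise the closure would be a Levi subgroup and the class of $\eta$ would vanish.

The Hodge filtration and the zero section modulo $\Fil^1$ give a reduction to $Q=Q_0\ltimes\Fil^1$, with $Q_0$ parabolic. Here $\dim G'/Q=q$. The developing map is $(\Phi_\sigma,\,f\bmod\Fil^1)$, where $df=\eta$. Its derivative sends $\ker d\Phi_\sigma$ into the proper subspace $\Fil^0/\Fil^1$ of $\fg_{\sigma,\C}/\Fil^1$. So it is nowhere submersive, contrary to Lemma \ref{develop}.
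\end{proof}

\subsection{Metrics and local monodromy}\label{local}
From now on $m\ge q$. A point $x\in\cD_\sigma$ gives a Cartan decomposition $\fg_\sigma=\mathfrak k\oplus\mathfrak p$, a norm $|\cdot|_x$ from the Killing form, and a central element $h_x\in\mathfrak k$ that induces the complex structure on $\mathfrak p$. We write $d$ for the corresponding distance.

For a nonzero vector $\xi$ in $\det T\cD$, put $\phi(\xi)=\frac1n\log\|\xi\|^2$. With $dd^c=\frac{i}{2\pi}\partial\bar\partial$, we have
\[
dd^c\phi=\omega:=\av\omega_\sigma,
\]
where $\omega_\sigma$ is the Bergman form of $\cD_\sigma$. The complex group $\prod_{\sigma\in\Sigma} G_\sigma(\C)$ acts on the compact dual of $\cD$ and on its anticanonical bundle.

Let $\Ub$ be a smooth projective compactification of $U$ with simple normal crossings boundary. Let $D$ be the sum of the boundary components whose local monodromy $\gamma\in\Gamma$ is nontrivial. Near a smooth point of the boundary we use coordinates $(t,w)$ in which the boundary is $t=0$. Local monodromy is quasi-unipotent \cite{Sch}, so there are two cases.

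\emph{Finite order.} If $\gamma$ has order $\ell$, then $\Phi$ extends to a holomorphic map of $(t^{1/\ell},w)$ with values in $\cD$. It sends the boundary into the fixed locus $Y=\prod Y_\sigma$ of $\gamma$. Take Harish-Chandra coordinates centered on $Y$ in which $\gamma$ is diagonal. Write its eigenvalues as $e^{2\pi i\theta}$, with \emph{exponents} $\theta\in[0,1)$. Then
\begin{equation}\label{exponent}
\text{a coordinate of $\Phi$ with exponent $\theta$ is $t^\theta$ times a holomorphic function of $(t,w)$.}
\end{equation}
Let $\age_\sigma(\gamma)$ be the sum of the exponents at the place $\sigma$. If $\gamma\ne1$, it acts nontrivially on every $\cD_\sigma$, and we let $\theta_\sigma(\gamma)$ be its least nonzero exponent there.

\emph{Infinite order.} Let $N\ne0$ be the logarithm of the unipotent part of $\gamma$. Since $\fg$ contains a nonzero nilpotent element, $\Sigma$ consists of all the places. The element $N$ lies in the cone of a rational boundary component, and the Siegel domain realization gives
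\begin{equation}\label{semigroup}
e^{isN}\cD\subset\cD\qquad(s\ge0);
\end{equation}
see \cite[Ch.~III, \S\S4 and 7]{AMRT}. Write $t=e^{2\pi iz}$ and $y=\operatorname{Im}z$. By the nilpotent orbit theorem \cite{Sch}, there is $y_0$ such that
\begin{equation}\label{orbit}
e^{-i(y-y_0)N}\Phi(z,w)\ \text{ stays in a compact subset of }\cD
\end{equation}
for $y$ large, $0\le\operatorname{Re}z\le1$ and $w$ small.

\section{Hyperbolic estimates}

Call a function $u\colon\cD\to[-\infty,0]$ \emph{admissible} if it is $\Gamma$-invariant and $\omega$-plurisubharmonic, and $u\circ\Phi\not\equiv-\infty$. The aim of this section is the following estimate, in which nothing depends on $F$.

\begin{theorem}\label{boundary}
There are $c=c(r)>0$ and an admissible function $u$ such that every component of $D$ satisfies one of the following:
\begin{enumerate}[label=(\roman*)]
\item its monodromy $\gamma$ has finite order and $\av\age_\sigma(\gamma)\ge c$;
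\item $u\circ\Phi\le c\log|t|^2+O(1)$ along it.
\end{enumerate}
If $\V$ is split, then any $c<1/2\pi$ is allowed, and $u$ can be taken locally bounded.
\end{theorem}

We treat the two kinds of local monodromy in turn.

\subsection{Neighborhoods of cusps}
Suppose that some local monodromy has infinite order. Let $\cN$ be the set of all $\Gamma$-conjugates of the resulting elements $N$. It lies in a lattice of $\fg_\R$. For $X\in\fg_\R$ and a vector $\xi$ over $x\in\cD$, put
\[
\mu_X(x)=-\frac{d}{ds}\Big|_{s=0}\phi(e^{isX}\xi)=\av\mu_{X,\sigma}(x_\sigma),
\]
where $\mu_{X,\sigma}$ is the contribution of the factor $\cD_\sigma$. It is linear in $X$, invariant under the stabilizer of $x_\sigma$, and nonzero on $h_{x_\sigma}$. So it is a nonzero multiple of the Killing pairing of $X$ with $h_{x_\sigma}$. Therefore
\[
\mathcal C_\sigma=\{X\in\fg_\sigma:\mu_{X,\sigma}\ge0\text{ on }\cD_\sigma\}
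\]
is a closed invariant convex cone that contains no line.

\begin{Lemma}\label{moment}
Let $N\in\cN$ and $x\in\cD$.
\begin{enumerate}[label=(\alph*)]
\item We have $N\in\mathcal C_\sigma$ and $C^{-1}|N|_{x_\sigma}\le\mu_{N,\sigma}(x_\sigma)\le C|N|_{x_\sigma}$ for every $\sigma$.
\item There is $C_1=C_1(r)\geq 1$ such that $\mu_N(e^{iX}x)\le C_1\mu_N(x)$ whenever $X$ is a nonnegative combination of elements of $\cN$ that commute with each other and with $N$. In the split case $C_1=1$.
\item We have $\mu_N(e^{isN}x)\le C/s$ for $s>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We work at one place. Holomorphic self-maps of $\cD_\sigma$ do not increase the invariant volume form. So \eqref{semigroup} gives $N\in\mathcal C_\sigma$.

Suppose that $X\in\mathcal C_\sigma$ and $\mu_{X,\sigma}(x)=0$. The average of $X$ under the connected stabilizer of $x$ is a multiple of $h_x$, and hence is zero. The nonnegative function $\mu_{X,\sigma}$ then has mean zero on every orbit of the stabilizer, so $X=0$. Compactness of the unit sphere now gives (a). The constant depends only on $r$, since only finitely many real Lie algebras occur.

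As $N$ is nilpotent, its components in $\mathfrak k$ and $\mathfrak p$ have equal norms. By (a), $\mu_{N,\sigma}$ is therefore comparable to the Kobayashi length of the vector field defined by $N$. On $\mathbb H$ the two are proportional. The self-map $e^{iX}$ preserves this vector field, so the Schwarz lemma gives (b). The Schwarz lemma for the map $\zeta\mapsto e^{\zeta N}x$ on the upper half-plane gives (c).
\end{proof}

\begin{Lemma}\label{commute}
There is $\epsilon=\epsilon(r)>0$ such that, for every $x\in\cD$, the elements of
$\cA(x)=\{N\in\cN:\mu_N(x)<\epsilon\}$
commute. In the split case we may take $\epsilon=2$.
\end{Lemma}

\begin{proof}
Let $N$ come from $\gamma$, and let $\zeta_i$ be the distinct eigenvalues of $\Ad\gamma$ over $F$. The projector onto the $i$th generalized eigenspace is a polynomial in $\Ad\gamma$. Its coefficients become algebraic integers after multiplication by a power, bounded in terms of $q$, of $\prod_{j\ne i}(\zeta_i-\zeta_j)$. On that eigenspace, $\ad N$ is the truncated logarithm of $\zeta_i^{-1}\Ad\gamma$. Hence
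\[
\Delta_N\ad N\in\overline\Z[\Ad\gamma]
\]
for a nonzero algebraic integer $\Delta_N$ whose conjugates all have absolute value at most $C$.

Let $N,N'\in\cA(x)$. The trace of a word of length $l\ge1$ in $\Delta_N\ad N$ and $\Delta_{N'}\ad N'$ is an algebraic integer. By Lemma \ref{moment}(a) and the AM--GM inequality, the geometric mean of the absolute values of its conjugates is at most $q(C\epsilon)^l$. For small $\epsilon$ all these traces vanish. Fix $\sigma$, and let $\mathfrak n\subset\fg_\sigma$ be the Lie algebra generated by $N$ and $N'$. It follows that $\ad X$ is nilpotent for every $X\in\mathfrak n$.

The cone $\mathcal C=\mathcal C_\sigma\cap\mathfrak n$ spans an ideal of $\mathfrak n$ containing $N$ and $N'$, so it spans $\mathfrak n$. Let $X$ be an interior point. The unipotent group $e^{\R\ad X}$ preserves $\mathcal C\cap(X-\mathcal C)$, which is bounded and has nonempty interior. So $X$ is central in $\mathfrak n$. Interior points span $\mathfrak n$, and therefore $\mathfrak n$ is abelian.

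In the split case, regard $N$ and $N'$ as $2\times2$ matrices. The corresponding monodromies are $1+N$ and $1+N'$, so $\tr(NN')=\tr\bigl((1+N)(1+N')\bigr)-2$ is an algebraic integer. If $N$ generates translation by $\nu$, then $\mu_{N,\sigma}(z)=2\nu/\operatorname{Im}z$. This is twice the operator norm of $N$ at $z$. For $\epsilon=2$, the norm of $\tr(NN')$ therefore has absolute value less than $1$. So $\tr(NN')=0$, and $N$ and $N'$ are proportional.
\end{proof}

In the split case, the constant in the next proposition is the one found in \cite[\S2]{BT}.

\begin{Proposition}\label{cusps}
For every $c<\epsilon/(4\pi C_1)$ there is a locally bounded admissible function $u$ satisfying Theorem \ref{boundary}(ii) along every component with monodromy of infinite order.
\end{Proposition}

\begin{proof}
Choose $c'>0$ with $4\pi c<c'<\epsilon/C_1$. For a finite commuting set $\cA\subset\cN$, define
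\[
u_\cA(x)=\inf\Big\{\phi(e^{-iX}\xi)-\phi(\xi)-c'\sum_{N\in\cA}s_N\ :\ X=\sum_{N\in\cA}s_NN,\ s_N\ge0,\ e^{-iX}x\in\cD\Big\},
\]
where $\xi$ lies over $x$. Clearly $u_\cA\le0$. By \eqref{semigroup}, the condition $e^{-iX}x\in\cD$ persists when the $s_N$ decrease. By Lemma \ref{moment}(c), it forces $s_N\le C/\mu_N(x)$. Also $\phi(e^{-iX}\xi)\ge\phi(\xi)$. Hence $u_\cA$ is locally bounded.

Let $\xi(x)$ be a holomorphic frame over a small ball. Consider the pairs $(x,\zeta)$ with $\zeta\in\C^{\cA}$, $\operatorname{Im}\zeta_N>0$ and $e^{-\sum\zeta_NN}x\in\cD$. They form a pseudoconvex domain, since $\cD$ is Stein. Its fibers over the ball are connected tubes. The function
\[
\phi\bigl(e^{-\sum\zeta_NN}\xi(x)\bigr)-c'\sum\operatorname{Im}\zeta_N
\]
is plurisubharmonic and independent of $\operatorname{Re}\zeta$. Kiselman's minimum principle \cite{Kis} says that its infimum over $\zeta$ is plurisubharmonic. Thus $\omega+dd^cu_\cA\ge0$.

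Suppose that $N\in\cA$ has $\mu_N(x)\ge C_1c'$. The derivative in $s_N$ of the quantity being minimized is $\mu_N(e^{-iX}x)-c'$, which is nonnegative by Lemma \ref{moment}(b). So removing $N$ from $\cA$ does not change $u_\cA(x)$.

By Lemma \ref{moment}(a), the union of the sets $\cA(x)$ over a compact subset of $\cD$ is finite. Put $u(x)=u_{\cA(x)}(x)$. Since $C_1c'<\epsilon$, the previous paragraph shows that $u=u_{\cA(x_0)}$ near any point $x_0$. So $u$ is admissible and locally bounded.

Finally, let $x=\Phi(z,w)$ with $y$ large, and let $x'=e^{-i(y-y_0)N}x$ as in \eqref{orbit}. Lemma \ref{moment}(c) gives $N\in\cA(x)$ and
\[
u(x)\le\int_0^{y-y_0}\mu_N(e^{isN}x')\,ds-c'(y-y_0)\le-c'y+O(\log y).
\]
Since $\log|t|^2=-4\pi y$, this is the required bound.
\end{proof}

\subsection{Neighborhoods of fixed loci}
Fix $\kappa=\kappa(r)>0$ such that $2\kappa|h_x|_x\le1$ on every $\cD_\sigma$.

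\begin{Lemma}\label{tube}
Let $Y=\prod Y_\sigma$, where $Y_\sigma\subsetneq\cD_\sigma$ is a closed connected totally geodesic complex submanifold, and write $d_\sigma=d(x_\sigma,Y_\sigma)$. Let $\Theta\subset\R_{>0}^\Sigma$ be finite. There is a quasi-plurisubharmonic function $u_Y\le0$ on $\cD$, depending equivariantly on $(Y,\Theta)$, such that:
\begin{enumerate}[label=(\alph*)]
\item $dd^cu_Y\ge-C\omega$, and $u_Y$ is locally bounded off $Y$;
\item $u_Y(x)=0$ unless $\av\theta_\sigma\sinh^2(\kappa d_\sigma)\le1$ for some $\theta\in\Theta$;
\item if $\theta\in\Theta$ and $d_\sigma=O(\varrho^{\theta_\sigma})$ for all $\sigma$ as $\varrho\to0$, then $u_Y\le\log\varrho^2+O(1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We first show that $\chi_\sigma=\log\tanh^2(\kappa d_\sigma)$ is plurisubharmonic. It is enough to check this off $Y_\sigma$. Let $e=\nabla d_\sigma$, let $I$ be the complex structure, and let $v\perp e$. Along the normal geodesic from $Y_\sigma$, the second variation formula gives
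\[
\Hess d_\sigma(v,v)=\int_0^{d_\sigma}\bigl(|V'|^2+|[V,e]|^2\bigr),
\]
where $V$ is a Jacobi field with $V(0)$ tangent to $Y_\sigma$ and $V(d_\sigma)=v$. Put $f=\langle V,Ie\rangle$, so that $f(0)=0$. Pairing $[V,e]$ with $h_x$ gives $|[V,e]|\ge2\kappa|f|$. Hence
\[
\Hess d_\sigma(v,v)\ge\int_0^{d_\sigma}(f'^2+4\kappa^2f^2)\ge2\kappa\coth(2\kappa d_\sigma)\langle v,Ie\rangle^2.
\]
This bound holds for all $v$, since $e$ is in the kernel of both sides. The increasing function $\chi(s)=\log\tanh^2(\kappa s)$ satisfies $\chi''=-2\kappa\coth(2\kappa s)\chi'$. It follows that $\Hess\chi_\sigma(v,v)+\Hess\chi_\sigma(Iv,Iv)\ge0$, as claimed.

For $p\in[-\infty,0)^\Sigma$, put
\[
R(p)=-\av\log(1-e^{p_\sigma}),\qquad
\widetilde R(p)=\inf_{s_\theta\ge0}\Big(R\big(p+\sum_{\theta\in\Theta}s_\theta\theta\big)-\sum_{\theta\in\Theta}s_\theta\Big),
\]
where $R=+\infty$ outside its domain. Both functions are convex and nondecreasing, so $\widetilde R\circ\chi$ is plurisubharmonic for $\chi=(\chi_\sigma)$. Define $u_Y=\widetilde R\circ\chi-R\circ\chi$.

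The function $R\circ\chi=2\av\log\cosh(\kappa d_\sigma)$ is smooth, and $dd^c(R\circ\chi)\le C\omega$ by the Hessian comparison theorem. A lower bound on any one $\chi_\sigma$ bounds the allowed $s_\theta$. This proves (a). The derivative of $R$ at $\chi(x)$ in the direction $\theta$ is $\av\theta_\sigma\sinh^2(\kappa d_\sigma)$, so (b) follows from convexity. For (c), take $s_\theta=-\log\varrho^2-s_0$ with $s_0$ a large constant, and set the other parameters to zero.
\end{proof}

Put $\delta=n/[F:\Q]$. Let $\gamma\in\Gamma\setminus\{1\}$ have finite order. We claim that
\begin{equation}\label{roots}
\av\theta_\sigma(\gamma)\ge(\delta/C)^4,\qquad \av\log\bigl(1/\theta_\sigma(\gamma)\bigr)\le4\log(C/\delta).
\end{equation}
Indeed, for $\ell>1$, consider the proportion of primitive $\ell$th roots of unity with exponent at most $s$. It is zero for $s<1/\ell$, and by inclusion--exclusion it is at most $s+C\ell^{-1/2}$. So it is always at most $C\sqrt s$, and the mean of $\theta^{-1/4}$ over these roots is at most $C$. The $q[F:\Q]$ eigenvalues of $\Ad\gamma$ over $\Q$ form complete Galois orbits. Therefore $\av\theta_\sigma(\gamma)^{-1/4}\le C/\delta$, and Jensen's inequality gives \eqref{roots}.

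Thus the mean age can be small only when most places are compact. In that case we use the following consequence of the height gap theorem.

\begin{theorem}(\cite{Bre})\label{gap}
There is $\epsilon_1=\epsilon_1(q)>0$ with the following property. Let $T\subset\mathrm{SL}_q(F)$ be a finite set preserving an $\mathcal O_F$-lattice, and choose an operator norm at each real place. If $\sum_\sigma\log\max_{\gamma\in T}\|\gamma\|_\sigma\le\epsilon_1[F:\Q]$, then $T$ generates a virtually solvable group.
\end{theorem}

\begin{Proposition}\label{elliptic}
There is $\delta_0=\delta_0(r)\in(0,1)$ such that Theorem \ref{boundary} holds whenever $\delta<\delta_0$.
\end{Proposition}

\begin{proof}
As $\delta<1$, there is a compact place. So $\Gamma$ embeds in $\mathrm O(q)$, and all local monodromies have finite order. There is an integer $j=j(q)$ such that the $j$th powers in any virtually solvable subgroup of $\mathrm O(q)$ commute. This follows from Jordan's theorem: the closure of such a group is a finite extension of a torus, and so contains a dense increasing union of finite subgroups.

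Call a conjugate $\gamma\ne1$ of a local monodromy \emph{small} if $\age_\sigma(\gamma)<1/j$ for some $\sigma\in\Sigma$. If $\gamma$ is not small, then (i) holds with the constant $1/j$. Suppose that $\gamma$ is small at $\sigma$. Since $\fg_{\sigma,\C}=\mathfrak p^+\oplus[\mathfrak p^+,\mathfrak p^-]\oplus\mathfrak p^-$, every eigenvalue of $\Ad\gamma$ there is $e^{2\pi i\theta}$ with $|\theta|<1/j$. So $\gamma$ and $\gamma^j$ have the same fixed subspace $\mathfrak z\subset\fg$. This subspace determines the fixed locus of $\gamma$, namely $Y_\sigma=\{x:h_x\in\mathfrak z_\sigma\}$.

Let $\mathcal Y$ be the set of fixed loci of small elements, and let $b=2^q$. We claim that for some $\epsilon_2=\epsilon_2(r)>0$, each $x\in\cD$ satisfies
\begin{equation}\label{near}
\sum_{\sigma\in\Sigma}d(x_\sigma,Y_\sigma)<\epsilon_2[F:\Q]
\end{equation}
for at most $b$ members $Y$ of $\mathcal Y$. Otherwise, choose small elements $\gamma_0,\dots,\gamma_b$ whose fixed loci are distinct and satisfy \eqref{near}. Use invariant norms at the compact places. At the other places, $\log\|\Ad\gamma_i\|_{x_\sigma}$ is at most $C$ times the distance from $x_\sigma$ to the fixed locus of $\gamma_i$. For small $\epsilon_2$, Theorem \ref{gap} shows that the $\gamma_i^j$ commute. Their fixed subspaces are then sums of joint eigenspaces, and there are at most $2^q$ such sums. This is a contradiction.

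For $Y\in\mathcal Y$, apply Lemma \ref{tube} to the finite set of vectors $(\theta_\sigma(\gamma))_\sigma$, where $\gamma$ is small with fixed locus $Y$. If $u_Y(x)\ne0$, then $\av\theta_\sigma\cosh^2(\kappa d_\sigma)\le2$ for one of these vectors. Jensen's inequality and \eqref{roots} give
\[
\sum_{\sigma\in\Sigma}d_\sigma\le\frac{\delta}{2\kappa}\bigl(\log8+4\log(C/\delta)\bigr)[F:\Q].
\]
Choose $\delta_0$ so that the right side is less than $\epsilon_2[F:\Q]/2$. Then every point has a neighborhood on which at most $b$ of the $u_Y$ are nonzero. So $u=(Cb)^{-1}\sum_{Y\in\mathcal Y}u_Y$ is invariant and $\omega$-plurisubharmonic. It is finite off the countable union of the $Y$, and this union does not contain $\Phi(\widetilde U)$ by Proposition \ref{submersion}. Hence $u$ is admissible.

Along a component with small monodromy $\gamma$, \eqref{exponent} gives $d_\sigma=O(|t|^{\theta_\sigma(\gamma)})$. Lemma \ref{tube}(c) then gives (ii) with the constant $(Cb)^{-1}$.
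\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
By Proposition \ref{elliptic}, we may assume that $\delta\ge\delta_0$. Then \eqref{roots} gives (i) for every component with monodromy of finite order. If there are other components, take $u$ from Proposition \ref{cusps}; if not, take $u=0$.

In the split case, $\epsilon/(4\pi C_1)=1/2\pi$. If $\gamma\ne1$ has finite order, then $3-\tr\Ad\gamma$ is a nonzero algebraic integer with conjugates $4\sin^2(\pi\age_\sigma(\gamma))$. By the AM--GM inequality and the concavity of sine, $2\sin(\pi\av\age_\sigma(\gamma))\ge1$. Hence $\av\age_\sigma(\gamma)\ge1/6>1/2\pi$.
\end{proof}

\subsection{The thick part}
As in \cite[\S3]{Mem}, the monodromy forces the base to meet a thick part. Here thickness is measured by the mean displacement $d_x(\gamma)=\av d(x_\sigma,\gamma x_\sigma)$, for the metric of curvature $-1$.

\begin{Proposition}\label{thick}
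There is an absolute constant $\beta>0$ with the following property. Suppose that $\V$ is split. For all $p$ in a nonempty open subset of $\widetilde U$, there is an admissible function $u_p$ that is locally bounded off $\Gamma\Phi(p)$ and satisfies $u_p\le\beta\log d(\cdot,\Phi(p))^2+O(1)$ near $\Phi(p)$.
\end{Proposition}

\begin{proof}
Call $\gamma\ne1$ \emph{short} at $x$ if $d_x(\gamma)<1/10$. We claim that two short elements $\gamma,\gamma'$ commute. Let $s_\sigma$ be the sum of their displacements at $x_\sigma$. The stabilizer of $x_\sigma$ is abelian, so the polar decomposition in $\mathrm{SL}_2(\R)$ gives
\[
|\sigma(\tr[\gamma,\gamma'])-2|\le2(e^{s_\sigma}-1).
\]
The function $\log(e^s-1)$ is concave, and $2(e^{1/5}-1)<1$. So the algebraic integer $\tr[\gamma,\gamma']-2$ vanishes.

Suppose that the commutator is nontrivial. Then it is unipotent, and $\gamma,\gamma'$ lie in the Borel subgroup containing it. The element $\gamma$ acts on the unipotent radical by a totally positive unit $\lambda\in F$, and $|\sigma(\lambda)-1|\le e^{s_\sigma}-1$. The same estimate gives $\lambda=1$, and likewise for $\gamma'$. So both elements lie in the unipotent radical and commute, a contradiction.

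Commuting nontrivial elements of $\mathrm{PSL}_2(\R)$ have the same centralizer. If there were a short element at every point of $\Phi(\widetilde U)$, its centralizer at a fixed place would be locally constant on $\widetilde U$. It would then be normalized by $\Gamma$, contrary to Zariski density. Hence $d_{\Phi(p)}(\gamma)\ge1/20$ for all $\gamma\ne1$ and all $p$ in a nonempty open set.

Apply Lemma \ref{tube} with $Y=\{\Phi(p)\}$ and $\Theta=\{(\theta_0,\dots,\theta_0)\}$. For a large absolute constant $\theta_0$, the function $u_Y$ is supported within mean distance $1/100$ of $\Phi(p)$. Its $\Gamma$-translates then have disjoint, locally finite supports. Their sum, divided by the constant in Lemma \ref{tube}(a), is the required function.
\end{proof}

\section{Canonical volume}

Put $k=m$ if $\V$ is split, and $k=\lfloor m/q\rfloor$ otherwise. Since $m\le\dim\cD$, we have $k\le n$. Also $\dim\cD_S\le m$ whenever $|S|=k$. We describe a singular metric on a canonical bundle by its local weights $\psi$, so that its curvature is $dd^c\psi$. The following is our form of the Arakelov inequality.

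\begin{Proposition}\label{arakelov}
There is a singular metric $\psi$ on $K_U$, smooth outside a proper analytic subset, with $dd^c\psi\ge k\,\Phi^*\omega$. Along a boundary component with monodromy $\gamma$ it satisfies:
\begin{enumerate}[label=(\alph*)]
\item $\psi\le-\log|t|^2+O(1)$ in all cases;
\item $\psi\le\bigl(k\av\age_\sigma(\gamma)-1\bigr)\log|t|^2+O(1)$ if $\gamma$ has finite order;
\item $\psi\le O(1)$ if $\gamma=1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $S\subset\Sigma$ have $k$ elements. Let $J_S$ be the component of $\bigwedge^md\Phi$ in
\[
\det T\cD_S\otimes{\textstyle\bigwedge}^{m-\dim\cD_S}\,T\cD_{\Sigma\setminus S}.
\]
At a general point, $d\Phi$ is injective and $d\Phi_S$ is surjective by Proposition \ref{submersion}. So $J_S\ne0$. In local coordinates, $\psi_S=\log\|J_S\|^2$ is the weight of a metric on $K_U$.

The first tensor factor has curvature $-\sum_{\sigma\in S}\omega_\sigma$, and the second is Griffiths seminegative. Hence $dd^c\psi_S\ge\sum_{\sigma\in S}\Phi^*\omega_\sigma$. Let $\psi$ be the mean of the $\psi_S$. Each place lies in a fraction $k/n$ of the sets $S$, so $dd^c\psi\ge k\,\Phi^*\omega$.

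By the Schwarz lemma, $d\Phi(t\partial_t)$ and the $d\Phi(\partial_{w_i})$ are bounded. This gives (a). Every minor occurring in $J_S$ involves all the coordinates of $\cD_S$, so \eqref{exponent} gives (b). If $\gamma=1$, then $\Phi$ extends holomorphically, which gives (c).
\end{proof}

Let $c=c(r)$ be as in Theorem \ref{boundary}. Choose $m_0(r)\geq r^2$ with $\lfloor m_0(r)/r^2\rfloor>11/(10c)$. For the rest of the paper we assume that
\begin{equation}\label{large}
m\ge m_0(r),\qquad\text{or}\qquad\V\text{ is split and }m\ge7.
\end{equation}
In the split case we take $c=0.158<1/2\pi$, so that $11/(10c)<7$. In both cases $\lambda:=11/(10c)$ is less than $k$.

\begin{Proposition}\label{big}
The divisor $K_{\Ub}-\frac1{10}D$ is big.
\end{Proposition}

\begin{proof}
Let $u$ be as in Theorem \ref{boundary}, and put $\Psi=\psi+\lambda\,u\circ\Phi$. Then $dd^c\Psi\ge(k-\lambda)\Phi^*\omega$. Along every component of $D$,
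\[
\Psi\le\tfrac1{10}\log|t|^2+O(1).
\]
This follows from Proposition \ref{arakelov}(b) in case (i) of Theorem \ref{boundary}, and from Proposition \ref{arakelov}(a) in case (ii). Along the other boundary components, $\Psi$ is bounded above.

Plurisubharmonic functions extend across divisors along which they are bounded above, and across sets of codimension two. So $\Psi$ defines a metric on $K_{\Ub}-\frac1{10}D$ whose curvature is a positive current $T$. By \cite[Theorem 1.2]{Bou}, the volume of a line bundle is at least $\int T_{\mathrm{ac}}^m$ for any closed positive current $T$ in its class. Here this integral is positive, since $\Phi$ is generically immersive.
\end{proof}

\begin{Proposition}\label{growth}
If $\V$ is split and $m>7$, then $\widetilde{\vol}_U\ge\bigl(\beta(m-7)\bigr)^m$.
\end{Proposition}

\begin{proof}
Choose $p$ as in Proposition \ref{thick} so that $\psi$ is smooth and $\Phi$ is immersive near $p$. Then $\Psi+(m-7)\,u_p\circ\Phi$ extends to a semipositive metric on $K_{\Ub}$. It has an isolated pole at the image of $p$, with Lelong number at least $\beta(m-7)$.

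Fix $0<\nu<\beta(m-7)$ and coordinates $z$ centered at the pole. On a small ball, replace the weight by its maximum with $\nu\log(|z|^2+\varepsilon)-s_0$. For $s_0$ large, this changes nothing near the boundary of the ball, so the metric remains semipositive. The new term dominates on a smaller ball that does not depend on $\varepsilon$. Its Monge--Amp\`ere mass there tends to $\nu^m$ as $\varepsilon\to0$. By \cite[Theorem 1.2]{Bou}, $\vol(K_{\Ub})\ge\nu^m$.
\end{proof}

\section{Finiteness of monodromy and torsion}

Fix $r$ and $v$. Let $\mathcal F$ be one of the following two classes of simple variations of rank $r$, without isotrivial directions, on bases of canonical volume at most $v$:
\begin{itemize}
\item those with $\dim U=m$, for a fixed $m\ge m_0(r)$;
\item the split ones with $\dim U\ge7$.
\end{itemize}

\begin{theorem}\label{finite}
The projective monodromy groups of the representations $V_\tau$, for all $\V\in\mathcal F$ and all $\tau$, form finitely many conjugacy classes in $\mathrm{PGL}_r(\C)$. Only finitely many trace fields occur.
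\end{theorem}

\begin{proof}
In the split case, Proposition \ref{growth} bounds $m$ in terms of $v$. So we may fix $m$ in both cases. Shrinking $U$ changes neither its canonical volume nor the monodromy group.

\emph{A bounded model.} By Proposition \ref{big}, $K_{\Ub}$ is big. There is $e=e(m)$ such that $|eK|$ is birational on every smooth projective $m$-fold of general type \cite{HM,Tak,Tsuji}. Compose this map with a general projection, shrink $U$, and blow up $\Ub$. We obtain a birational morphism
\[
f\colon\Ub\longrightarrow X\subset\mathbb P^{m+1}
\]
onto a hypersurface, such that $eK_{\Ub}-L$ is effective for $L=f^*\mathcal O(1)$. Hence $\deg X=L^m\le e^mv$.

The preimage of a general plane section of $X$ is a smooth curve, birational to a plane curve of degree $\deg X$. Adjunction gives $K_{\Ub}\cdot L^{m-1}\le(\deg X)^2$. Proposition \ref{big}, applied to the new compactification, gives
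\[
D\cdot L^{m-1}\le10\,K_{\Ub}\cdot L^{m-1}\le10\,(e^mv)^2.
\]
So the divisorial part $D'$ of $f(D)$ has bounded degree. The pairs $(X,D')$ lie in finitely many algebraic families. By semialgebraic triviality \cite{Har}, the manifolds $X^\circ=X_{\mathrm{reg}}\setminus D'$ have finitely many homeomorphism types. In particular, $\pi=\pi_1(X^\circ)$ belongs to a finite list of finitely presented groups.

\emph{Descent of the monodromy.} Outside a closed subset of codimension at least two, $f^{-1}$ identifies $X^\circ$ with an open subset of $\Ub\setminus D$. By the definition of $D$, the representation $\rho$ extends to $\pi_1(\Ub\setminus D)$. So it defines a representation of $\pi$ with the same image $\Gamma$. The varieties $X^\circ$ and $U$ have a common dense open set $U'$. The group $H^1(\pi,\fg)$ injects into $H^1(U',\fg)$, which vanishes by Proposition \ref{rigid}.

\emph{Conclusion.} For any place $\sigma$, the group $G_\sigma(\C)$ is one of finitely many adjoint simple groups. The vanishing of $H^1$ implies that the conjugacy class of $\rho$ is open in the variety $\operatorname{Hom}(\pi,G_\sigma(\C))$ \cite{Weil}. Each irreducible component of this variety contains at most one open class. So there are finitely many possibilities for $\Gamma\subset G_\sigma(\C)$ up to conjugacy, and hence for its trace field. Finally, each of these complex groups has finitely many homomorphisms to $\mathrm{PGL}_r(\C)$ up to conjugacy.
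\end{proof}

\begin{theorem}\label{torsion}
There is an integer $M\ge1$ that annihilates $H^0(U,\V\otimes\Q/\Z)$ for every $\V\in\mathcal F$.
\end{theorem}

\begin{proof}
Fix $\tau$, and let $\Lambda\subset\mathrm{SL}(V_\tau)$ be the commutator subgroup of the linear monodromy group. It depends only on the projective monodromy group. By Theorem \ref{finite}, it lies in a finite list up to conjugacy. Since $\V$ is simple, $\Lambda$ acts irreducibly and nontrivially.

By Burnside's theorem, $\Lambda$ spans $\End(V_\tau)$. The elements $\gamma-1$, for $\gamma\in\Lambda$, span a nonzero two-sided ideal, so they also span $\End(V_\tau)$. Hence some combination
\[
\alpha=\sum_i n_i(\gamma_i-1),\qquad n_i\in\Z,\quad\gamma_i\in\Lambda,
\]
is invertible. Fix one such combination for each group in the list.

The same formula defines an $E$-linear endomorphism of $V_\Q$ that preserves $V_\Z$. The map $\End_E(V_\Q)\to\End(V_\tau)$ is injective. So the minimal polynomial of this endomorphism over $\Q$ is determined by the matrix $\alpha$. It is monic and integral, and its constant term $M_\alpha$ is nonzero. An invariant element of $V_\Z\otimes\Q/\Z$ is killed by $\alpha$, and therefore by $M_\alpha$. Take for $M$ the product of the finitely many integers $|M_\alpha|$.
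\end{proof}

These two theorems give Theorem \ref{C}. For Theorem \ref{A}, take $U=Z_{\mathrm{reg}}$ and let $\V$ be the first homology of $A$, which is simple and split by Lemma \ref{RM}. A rational torsion section extends over $U$, because the torsion subschemes of $A$ are finite \'etale. Thus $A(Z)_{\mathrm{tor}}=H^0(U,\V\otimes\Q/\Z)$. For Corollary \ref{B}, apply Theorem \ref{finite} to the rank three variation of Lemma \ref{RM}, whose trace field on a generic subvariety is $E$.

\end{document}
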